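\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\def\ord{\operatorname{ord}\nolimits}
\newcommand{\lle}{\preccurlyeq}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title[Amplification and sub-Weyl subconvexity]{Amplification and sub-Weyl subconvexity for Dirichlet $L$-functions to smooth moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $L(\frac12,\chi)\ll P^{1/8}q^{9/56+\epsilon}$ for every Dirichlet character $\chi$ to every modulus $q$, where $P$ is the largest prime factor of $q$. This extends the sub-Weyl bounds of Mili\'cevi\'c (prime powers) and Irving (smooth squarefree moduli) to all smooth moduli, and lowers the exponent from about $0.1645$ to $\frac9{56}\approx0.1607$. For $q=p^n$, we save a power over the Weyl bound, uniformly in $p$, for every $n\geqslant11$. The proof combines an amplified short second moment with a large sieve inequality over the terms of the amplifier.
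\end{abstract}

\maketitle

\section{Introduction and statement of results}

The subconvexity problem asks how large an $L$-function can be on its critical line. For the Riemann zeta-function, van der Corput's $A$- and $B$-processes give $\zeta(\frac12+it)\ll(1+|t|)^{\theta+\epsilon}$ with the Weyl exponent $\theta=\frac16$. Iterating them leads down to Rankin's constant $\theta_0\approx0.1645$ and no further. By a different method, Bombieri and Iwaniec \cite{BI} obtained $\frac9{56}$, which Bourgain \cite{Bou} has lowered to $\frac{13}{84}$.

For a character $\chi$ modulo $q$, the bound $L(\frac12,\chi)\ll q^{\theta+\epsilon}$ was proved with $\theta=\frac3{16}$ by Burgess \cite{Bur} and with $\theta=\frac16$ by Petrow and Young \cite{PY}. Heath-Brown \cite{HB1} had earlier reached $\frac16$ when $q$ has a divisor near $q^{1/3}$. Mili\'cevi\'c \cite{Mil} was the first to go below $\frac16$. For $q=p^n$ and every $\theta>\theta_0$, he proved that
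\begin{equation}\label{Source}
L(\tfrac12,\chi)\ll p^{r}q^{\theta}(\log q)^{1/2}
\end{equation}
with some $r=r(\theta)$. His explicit version $p^{7/41}q^{27/164+\epsilon}$ beats the Weyl bound for $n\geqslant85$. Irving \cite{Irv} obtained the exponent $\frac{27}{164}+O(\delta)$ for squarefree $q$ with no prime factor above $q^\delta$; see also Wu and Xi \cite{WX}. These works use arithmetic versions of the $A$- and $B$-processes, so they too are limited by $\theta_0$.

Our main result passes this limit and makes no assumption on the shape of the modulus.

\begin{theorem}\label{Main}
Let $\chi$ be a Dirichlet character modulo $q>1$, and let $P$ be the largest prime factor of $q$. Then
\[ L\left(\frac12,\chi\right)\ll_\epsilon P^{1/8}q^{9/56+\epsilon}. \]
\end{theorem}

For prime powers, this improves both exponents in the explicit version of \eqref{Source}. In general, it beats the Weyl bound whenever $P\leqslant q^{1/21-\delta}$. For powers of a fixed prime, one expects deeper $p$-adic analysis to give smaller exponents, as real analysis does for $\zeta(s)$. The point of Theorem~\ref{Main} is that it also holds, for example, for squarefree $q$, where $\chi$ has no Taylor expansion on which to run the method of \cite{BI}.

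We can also remove the factor $p^r$ from \eqref{Source}, at the cost of a smaller saving, for much lower powers.

\begin{theorem}\label{Powers}
There is an absolute constant $\delta>0$ such that
\[ L\left(\frac12,\chi\right)\ll q^{1/6-\delta}, \]
with an absolute implied constant, for every character $\chi$ modulo $q=p^n$ with $n\geqslant11$ or $n\in\{8,9\}$.
\end{theorem}

Both theorems rest on an estimate in terms of a factorization of $q$.

\begin{definition}
A factorization $q=q_1q_2q_3$ is admissible if, for every prime $p$, the exponents $f_i=\ord_pq_i$ satisfy at least one of
\[ \textup{(i)}\ \ f_2+f_3\leqslant2\text{ and }f_2f_3=0,\qquad \textup{(ii)}\ \ f_1\geqslant1,\ f_2\geqslant1\text{ and }f_3\neq1. \]
\end{definition}

Every factorization of a squarefree number is admissible.

\begin{theorem}\label{Factor}
If $\chi$ is primitive modulo $q$ and $q=q_1q_2q_3$ is admissible, then
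\[ L\left(\frac12,\chi\right)\ll_\epsilon q^{\epsilon}\Big((q_2q_3)^{1/4}+q^{1/12}q_1^{1/6}\big(q_2^{1/12}+q_3^{1/24}\big)+(qq_1)^{1/8}q_3^{-1/32}\Big). \]
\end{theorem}

The best case is $(q_1,q_2,q_3)\approx(q^{5/14},q^{3/14},q^{6/14})$. Thus the exponent $\frac9{56}$ holds even for suitable products of three primes.

\medskip

Here is an outline of the proof. Put $Q=q/q_1$. The second moment over twists of $\chi$ by characters modulo $q_1$ bounds $|L(\frac12,\chi)|^2$ by about $q_1+Q^{1/2}$, as in \cite{HB1}. An amplifier of length $D$ changes this to $q_1/D+DQ^{1/2}$, which by itself does not beat the Weyl bound. However, the second term is a sum of about $D^2$ dual sums, one for each pair of primes $\ell_1,\ell_2$ in the amplifier. They have the shape
\begin{equation}\label{Shape}
\sum_{k}a_kK(\overline{\ell_1\ell_2}\,k)e(\alpha_{\ell_1,\ell_2}k),
\end{equation}
where $K$ is a complete sum modulo $Q$ and the coefficients $a_k$ \emph{do not depend on the pair}. We show that the sequences multiplying $a_k$ are almost orthogonal. This removes the factor $D$ from the second term when $q_1=q^{5/14}$ and $D=q^{1/28}$.

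The individual ingredients are well known. Friedlander and Iwaniec \cite{FI} amplified the second moment of Dirichlet $L$-functions, and Young \cite{You} has recently interpreted van der Corput's shifts as an amplified moment. Orthogonality of the dual sums attached to \emph{different} $L$-values underlies Heath-Brown's twelfth moment \cite{HB2}, its $q$-analogues by Nunes \cite{Nun} and Mili\'cevi\'c and White \cite{MW} (where the sum $K$ appears), and the improvements in \cite{dFP,MZ}. Archimedean versions of \eqref{Shape} occur in Jutila's method \cite{Jut}. What we have not seen before is the use of the amplifier to produce many almost orthogonal dual sums from a \emph{single} $L$-value.

The natural goal is a power saving over the Weyl bound for every modulus, and we do not reach it. In particular, we gain nothing for $q=p^n$ with $n\leqslant7$ or $n=10$. We also note two recent announcements, neither of which is used here. The zero-free half-plane $\operatorname{Re}s>\frac78$ of \cite{OAI} yields only the exponent $\frac3{16}$ by convexity. A proof of the generalized Riemann hypothesis has been claimed by Alp\"oge, as reported in \cite{LV}; we have not examined it. If confirmed, it would imply the Lindel\"of hypothesis and supersede all of the above bounds for $L(\frac12,\chi)$, ours included.

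We write $A\lle B$ if $A\ll_\epsilon q^\epsilon B$ for every $\epsilon>0$, and we may assume that $q$ is large. The function $e(x)=e^{2\pi ix}$ is extended to $\mathbb{Q}_p/\Z_p$ as usual, and $\bar x$ denotes an inverse to the relevant modulus. We often use that $\sum_{0<|h|\leqslant H}(h,q)\lle H$ and that $\prod_{p\mid q}C\lle1$ for constant $C$.

\section{Preliminaries on complete sums}

In this section and the next two, $\chi=\prod_{p\mid q}\chi_p$ is primitive, $q=q_1q_2q_3$ is admissible, and $Q=q_2q_3$. We first show that a divisor of $Q$ can be moved into $q_1$.

\begin{lemma}\label{Descent}
For every $g\mid Q$, there is an admissible factorization $q=(q_1g)q_2'q_3'$ with $q_2'\leqslant gq_2$ and $q_3/g^2\leqslant q_3'\leqslant q_3$.
\end{lemma}

\begin{proof}
We change nothing at primes $p\nmid g$. For $p\mid g$, let $f'=\ord_p(Q/g)$. If $f'\geqslant f_2+2$, then $f_3\geqslant3$, so $f_2\geqslant1$, and we take $(f_2',f_3')=(f_2,f'-f_2)$. Otherwise we take $(f_2',f_3')=(f',0)$. This is admissible, $f_2'\leqslant f_2+1$, and $f_3'\leqslant f_3$. Finally, $q_3'=Q/(gq_2')\geqslant q_3/g^2$.
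\end{proof}

Fix a sufficiently large absolute integer $\kappa\geqslant9$. Lemma~\ref{Descent} with $g=(6^\kappa,Q)$ changes each $q_i$ by a bounded factor. We may and do assume, therefore, that
\begin{equation}\label{Small}
p^\kappa\mid q_1\quad\text{if $p\leqslant3$ and $p\mid Q$}.
\end{equation}
This property is preserved by further applications of Lemma~\ref{Descent}.

For $d\mid q$, let $\chi^{[d]}=\prod_{p\mid q/d}\chi_p$, and define
\[ \mathcal{S}_d(h,y)=\sum_{x\bmod q/d}\chi^{[d]}(x+dh)\overline{\chi^{[d]}(x)}\,e\left(\frac{xy}{q/d}\right),\qquad K_d(k)=\frac{\mathcal{S}_d(1,k)}{(q/d)^{1/2}}. \]
The summand is periodic modulo $q/d$, since its $p$-component is $\chi_p(1+dh\bar x)$ if $p\nmid x$ and $0$ otherwise. The next lemma is an analogue of Selberg's identity for Kloosterman sums.

\begin{lemma}\label{Selberg}
For all $h,y\in\Z$,
\[ \mathcal{S}_{q_1}(h,y)=\sum_{g\mid(h,y,Q)}(gQ)^{1/2}K_{q_1g}\left(\frac{hy}{g^2}\right),\qquad |\mathcal{S}_{q_1}(h,0)|\leqslant(h,Q). \]
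\end{lemma}

\begin{proof}
For $d\mid q$ and $p^f\,\|\,q/d$ with $f\geqslant1$, put
\[ s_f(dh,y)=\sum_{x\bmod p^f}\chi_p(x+dh)\overline{\chi_p(x)}e(xy/p^f), \]
and put $s_0=1$. Substituting $ux$ for $x$ gives $s_f(dhu,y)=s_f(dh,uy)$ for $p\nmid u$. By this and the Chinese remainder theorem, the first claim reduces to
\begin{equation}\label{LocalSelberg}
s_f(dh,y)=\sum_{p^j\mid(h,y,p^f)}p^js_{f-j}(dp^j,hy/p^{2j}).
\end{equation}
This is clear if $p\nmid h$.

Let $f=1$. By primitivity, $s_1(d,0)=\sum_{z\not\equiv0}\chi_p(1+dz)=-1$. If $p\mid h$, both sides of \eqref{LocalSelberg} thus equal $-1$ when $p\nmid y$ and $p-1$ when $p\mid y$.

Let $f\geqslant2$. Then $\chi_p(1+dp^{f-1}z)=e(Az/p)$ for some $p\nmid A$. Replacing $x$ by $x+p^{f-1}z$ multiplies a nonzero summand of $s_f(dh,y)$ by
\begin{equation}\label{TopDigit}
e\Big(z\big(y-Ah\,\overline{x(x+dh)}\big)/p\Big).
\end{equation}
Hence $s_f(dh,y)=0$ if $p$ divides exactly one of $h$ and $y$. For $p\mid h$, the term $j=0$ in \eqref{LocalSelberg} therefore vanishes, and so does the left side unless $p\mid y$. If $p$ divides both $h$ and $y$, the left side is $p\,s_{f-1}(dp\cdot h/p,y/p)$, and \eqref{LocalSelberg} follows by induction on $f$.

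These computations also show that $\mathcal{S}_d(1,0)=\mu(q/d)$. So $\mathcal{S}_{q_1}(h,0)$ is the Ramanujan sum $\sum_{g\mid(h,Q)}g\mu(Q/g)$, which gives the second claim.
\end{proof}

We write $K=K_{q_1}$. It factors as
\begin{equation}\label{CRT}
K(k)=\prod_{p^f\|Q}K^{(p)}\big(k\,\overline{Q/p^f}\big),\qquad K^{(p)}(k)=p^{-f/2}s_f(q_1,k).
\end{equation}
We evaluate the factors by the standard $p$-adic method of stationary phase; compare \cite[\S12.3]{IK} and \cite{Mil,MW}.

\begin{lemma}\label{Stationary}
Let $p$ be odd, $j\geqslant2$, and $B=x_0+p\Z_p$. Let $\theta\in\Z_p[[x-x_0]]$ with $p\nmid\theta''(x_0)$. The sum of $e(\theta(x)/p^j)$ over $x\in B$ modulo $p^j$ vanishes unless $p\mid\theta'(x_0)$. In that case $\theta'$ has a unique zero $x^*\in B$, and the sum equals $\gamma p^{j/2}e(\theta(x^*)/p^j)$. Here $|\gamma|=1$, and $\gamma$ depends only on $p$, $j$, and $\theta''(x_0)\bmod p$.
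\end{lemma}

\begin{proof}
Let $i=\lfloor j/2\rfloor$. Averaging over shifts by multiples of $p^{j-i}$ restricts the sum to $p^i\mid\theta'(x)$. By Hensel's lemma, this means that $x^*$ exists and $x\equiv x^*\pmod{p^i}$. Since $3i\geqslant j$, we then have $\theta(x)\equiv\theta(x^*)+\frac12\theta''(x^*)(x-x^*)^2\pmod{p^j}$. What remains is a Gauss sum to the modulus $p^{j-2i}$.
\end{proof}

\begin{lemma}\label{Kernel}
Let $p^f\,\|\,Q$. Then $K^{(p)}(k)\ll1$ with an absolute constant, so that $K(k)\lle1$. Suppose further that $f\geqslant3$, and that $f>\kappa$ if $p\leqslant3$. Then there is an $A\in\Z_p^\times$ such that
\[ K^{(p)}(k)=\sum_{\substack{x\in\Z_p\\ kx(x+q_1)=A}}\gamma(x)e\left(\frac{\psi(k,x)}{p^f}\right),\qquad \psi(k,x)=\frac A{q_1}\log_p\left(1+\frac{q_1}x\right)+kx, \]
where $\gamma(x)\ll1$ depends only on $x$ modulo $p$ (modulo $8$ if $p=2$), and not on $k$.
\end{lemma}

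\begin{proof}
The bound is trivial if $p^f\ll1$, and it is Weil's bound if $f=1$. For $f=2$, \eqref{TopDigit} gives
\begin{equation}\label{Square}
K^{(p)}(k)=\sum_{\substack{0\leqslant x<p\\ kx(x+q_1)\equiv A\ (p)}}\chi_p(x+q_1)\overline{\chi_p(x)}e(kx/p^2),
\end{equation}
a sum of at most two terms.

In the remaining case, $p\mid q_1$ by admissibility. By \eqref{Small} and Postnikov's formula \cite[\S6]{Mil}, we have $\chi_p(1+q_1z)=e\big(A\log_p(1+q_1z)/(q_1p^f)\big)$ for a unit $A$. So $p^{f/2}K^{(p)}(k)$ is the sum of $e(\psi(k,x)/p^f)$ over units $x$ modulo $p^f$. The Taylor coefficients of $\psi$ at a unit $x$ lie in $\Z_p$, and
\[ \partial_x\psi=k-\frac A{x(x+q_1)},\qquad \frac12\partial_x^2\psi=\frac{A(x+q_1/2)}{x^2(x+q_1)^2}\in\Z_p^\times. \]
For odd $p$, we conclude by Lemma~\ref{Stationary}.

For $p=2$ we repeat its proof with $i=\lfloor f/2\rfloor$. The condition $2^i\mid\partial_x\psi$ says that $k$ is odd and $(x+q_1/2)^2\equiv A/k+q_1^2/4\pmod{2^i}$. This holds exactly when $x$ is congruent modulo $2^{i-1}$ to a root in $\Z_2$. Since $3(i-1)\geqslant f$, each root contributes a Gauss sum to the modulus $4$ or $8$.
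\end{proof}

\section{A large sieve inequality}

We now prove that the dilates of $K$ are almost orthogonal on short intervals. The local input is the following lemma. The Fourier coefficients of a function $G$ with period $N$ are normalized as $N^{-1}\sum_{k\bmod N}G(k)e(yk/N)$. We put $R=6^\kappa q_2$.

\begin{lemma}\label{Local}
Let $p\mid q_3$, $p^f\,\|\,Q$, and $p\nmid ab$. Then $F(k)=K^{(p)}(ak)\overline{K^{(p)}(bk)}$ is a sum of at most four functions $\Phi\ll1$ with the following property. For every $h\in\Z$, the function $k\mapsto\Phi(k+Rh)\overline{\Phi(k)}$ has period $p^{f_3}$ (or $p^{f_3+\kappa}$ if $p\leqslant3$), and all its Fourier coefficients are
\begin{equation}\label{LocalBound}
\ll p^{-f_3/2}(h,p^f)(a^2-b^2,p^f).
\end{equation}
The implied constants are absolute.
\end{lemma}

\begin{proof}
Write $H=Rh$. If $p\leqslant3$ and $f\leqslant\kappa$, the claim is trivial with $\Phi=F$. If $f\leqslant2$, we also take $\Phi=F$. Then $f=f_3$, and \eqref{LocalBound} is trivial unless $p\geqslant5$ and $p\nmid H(a^2-b^2)$. We assume this in the first two cases below.

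\medskip
\textbf{1. The case $f=1$.} Let $p\nmid k$. If $p\mid q_1$, then $K^{(p)}(k)$ is the normalized Kloosterman sum $p^{-1/2}\sum_{x\not\equiv0}e((A\bar x+kx)/p)$ with $p\nmid A$. If $p\nmid q_1$, we expand $\chi_p(1+q_1\bar x)$ in additive characters and obtain
\[ K^{(p)}(k)=\frac1{p^{1/2}\mathfrak{g}(\overline{\chi_p})}\sum_{\substack{x_1,x_2,z\in\mathbb{F}_p^\times\\ x_1x_2=q_1kz}}\overline{\chi_p(z)}\,e\left(\frac{x_1+x_2+z}p\right), \]
where $\mathfrak{g}$ is the Gauss sum. These are hypergeometric sums of types $(2,0)$ and $(2,1)$. By \cite[Theorem 8.4.2]{Ka2} and \cite[10.4.5]{Ka1}, $K^{(p)}$ is therefore, up to a constant of modulus one, the trace function of a lisse sheaf $\mathcal{K}$ on $\mathbb{G}_m$ with the following properties.
\begin{itemize}
\item It has rank $2$, is pure of weight $0$, and is geometrically irreducible.
\item Its monodromy at $0$ is a single unipotent Jordan block.
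\item Its Swan conductor at $\infty$ is $1$. Wild inertia there acts by two characters whose quotient is the Artin--Schreier character of $\pm c\sqrt k$ in type $(2,0)$ and of $\pm ck$ in type $(2,1)$, for some $c\neq0$.
\end{itemize}

Thus $F$ is the trace function of $\mathcal{F}=[a]^*\mathcal{K}\otimes[b]^*\mathcal{K}^\vee$ on $\mathbb{G}_m$. We claim that $\mathcal{F}$ is geometrically irreducible. It is pure, hence geometrically semisimple, and its Jordan blocks at $0$ have sizes $3$ and $1$. If it were reducible, it would have a summand $\mathcal{L}$ of rank one, and then $[a]^*\mathcal{K}\simeq[b]^*\mathcal{K}\otimes\mathcal{L}$. Comparing the quotients of the wild characters at $\infty$ would give $a\equiv\pm b\pmod p$, which we have excluded.

The translate of $\mathcal{F}$ by $H$ is ramified at $-H$, where every twist of $\mathcal{F}$ by an additive character is lisse. So these irreducible sheaves are not geometrically isomorphic. Their conductors are absolutely bounded, and Deligne's theorem, in the form of quasi-orthogonality of trace functions \cite[\S5]{FKMS}, gives
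\[ \sum_{k\bmod p}F(k+H)\overline{F(k)}e(yk/p)\ll p^{1/2}. \]

\medskip
\textbf{2. The case $f=2$.} We insert \eqref{Square} four times into
\[ \sum_{k\bmod p^2}F(k+H)\overline{F(k)}e(yk/p^2) \]
and sum $k$ over a class modulo $p$. This yields a factor $p$ and the condition $ax_1-bx_2-ax_3+bx_4+y=0$ in $\mathbb{F}_p$. Put $z_i=a(x_i+q_1/2)$ for odd $i$ and $z_i=b(x_i+q_1/2)$ for even $i$. The condition becomes $z_1-z_2-z_3+z_4+y=0$, where
\[ z_3^2=\frac{Aa}k+\frac{a^2q_1^2}4,\qquad z_4^2=\frac{Ab}k+\frac{b^2q_1^2}4, \]
and $z_1^2,z_2^2$ are the same expressions with $k+H$ in place of $k$.

The product of $y\pm z_1\pm z_2\pm z_3\pm z_4$ over all choices of signs is a rational function of $k$ of bounded degree. It is not identically zero, since its Laurent expansion at $k=0$ starts with $A^8(a-b)^8k^{-8}$. Only $O(1)$ classes of $k$ modulo $p$ can therefore contribute, and the sum is $O(p)$.

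\medskip
\textbf{3. The case $f\geqslant3$.} Here $f_1,f_2\geqslant1$ and $f_3\geqslant2$. Let $B$ run over the classes of units of $\Z_p$ modulo $p$, or modulo $p^\kappa$ if $p\leqslant3$. Translation by $H$ preserves each $B$. We expand functions on $B$ as power series in $(k-k_0)/4$, with $k_0\in B$.

By Lemma~\ref{Kernel}, the restriction of $F$ to $B$ is a sum of at most four terms $ce(\phi(k)/p^f)$. Here $c\ll1$ is constant, and $\phi(k)=\psi(ak,x_a(k))-\psi(bk,x_b(k))$ for analytic branches $x_a,x_b$ of the roots. We number these terms arbitrarily on each $B$. This defines the four functions $\Phi$, which vanish on $p\Z_p$.

Solving the quadratic equations gives
\[ a\Big(x_a+\frac{q_1}2\Big)=t\,(1+\eta k)^{1/2},\qquad b\Big(x_b+\frac{q_1}2\Big)=\tau t\,(1+\tau^2\eta k)^{1/2}, \]
where $t=t(k)$ is a branch of $(Aa/k)^{1/2}$, $\tau^2=b/a$, and $\eta=aq_1^2/(4A)$. Since $\partial_x\psi$ vanishes at the roots,
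\[ \phi'=ax_a-bx_b=\frac{(b-a)q_1}2+(1-\tau)\omega, \]
where
\[ \omega=t\sum_{j\geqslant0}\binom{1/2}j(1+\tau+\dots+\tau^{2j})(\eta k)^j. \]
By Taylor's formula, we have on $B$ that
\begin{equation}\label{Differenced}
\Phi(k+H)\overline{\Phi(k)}=c'e\left(\frac{(1-\tau)H\,\theta(k)}{p^f}\right),\qquad \theta=\sum_{j\geqslant0}\frac{H^j\omega^{(j)}}{(j+1)!},
\end{equation}
with a constant $c'\ll1$. The series $t$ and $\theta$ have coefficients in $\Z_p$. They are congruent modulo $p$ if $p\geqslant5$, and modulo $p^{\kappa-3}$ if $p\leqslant3$. This gives the stated period.

Let $\nu=\ord_p((1-\tau)h)$. Since $1-\tau$ divides $a-b$, we have
\[ (h,p^f)(a^2-b^2,p^f)\geqslant p^{\min(\nu,f)}. \]
There are at most two values of $\tau$, and we treat the classes $B$ belonging to each separately. If $\nu\geqslant f_3-1$, then $\nu\geqslant f_3/2$ and the trivial bound suffices. So let $j=f_3-\nu\geqslant2$. It is enough to bound the contribution to a Fourier coefficient by $O(p^{-j/2})$.

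Suppose that $p\geqslant5$. The relevant phase is $(u\theta(k)+yk)/p^j$, where the unit $u$ does not depend on $B$. We have $\theta'\equiv-t/(2k)$ and $\theta''\equiv3t/(4k^2)\not\equiv0\pmod p$. By Lemma~\ref{Stationary}, each class contributes at most $p^{-j/2}$. It contributes nothing unless $4y^2k^3\equiv u^2Aa\pmod p$, which holds for at most three classes.

Suppose that $p\leqslant3$. Then there are $O(1)$ classes $B$. Since $\kappa$ is large and $|t''|_p\asymp1$, we have on $B$ that
\[ |\theta(k+z)-\theta(k)-\theta'(k)z|_p\ll|z|_p^2,\qquad |\theta'(k+z)-\theta'(k)|_p\asymp|z|_p. \]
Cut $B$ into balls of radius $\asymp p^{-j/2}$ on which the phase in \eqref{Differenced} is linear modulo $\Z_p$. By the second estimate, only $O(1)$ of these balls contribute to a given Fourier coefficient.
\end{proof}

\begin{theorem}[Large sieve]\label{Sieve}
Let $N,X\geqslant1$. For all $c_m\in\mathbb{C}$ and $\alpha_m\in\mathbb{R}$,
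\begin{equation}\label{LS}
\sum_{|k|\leqslant X}\bigg|\sum_{\substack{1\leqslant m\leqslant N\\ (m,Q)=1}}c_mK(\bar mk)e(\alpha_mk)\bigg|^2\lle X(1+N\sigma)\sum_m|c_m|^2
\end{equation}
holds with $\sigma=X^{-1/2}\big(q_2^{1/2}+q_3^{1/4}\big)+q_3^{-1/4}$.
\end{theorem}

\begin{proof}
We open the square. The diagonal is acceptable because $K\lle1$. For $m\neq m'$, put $\Delta=(m^2-m'^2,Q)$. We will show that, for every real $\alpha$,
\begin{equation}\label{Gram}
\sum_{|k|\leqslant X}K(\bar mk)\overline{K(\bar m'k)}e(\alpha k)\lle\Delta^{1/2}X\sigma.
\end{equation}
Since $\Delta^{1/2}\leqslant(m-m',Q)+(m+m',Q)$, we have $\sum_{m'\neq m}\Delta^{1/2}\lle N$, and \eqref{LS} follows from $2|c_mc_{m'}|\leqslant|c_m|^2+|c_{m'}|^2$.

By \eqref{CRT} and Lemma~\ref{Local}, $K(\bar mk)\overline{K(\bar m'k)}$ is a sum of $\lle1$ products $\Psi(k)\Phi(k)$. Here $\Psi\lle1$ collects the primes $p\nmid q_3$ and has period $q_2$, while $\Phi$ is a product over $p\mid q_3$ of functions from Lemma~\ref{Local}. We split $k$ into classes modulo $R$ and apply the Cauchy--Schwarz inequality, as in \cite{HB1}. This gives
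\begin{equation}\label{VdC}
\bigg|\sum_{|k|\leqslant X}\Psi(k)\Phi(k)e(\alpha k)\bigg|^2\lle RX+R\sum_{0<|h|\leqslant2X/R}\bigg|\sum_{k\in I_h}\Phi(k+Rh)\overline{\Phi(k)}\bigg|
\end{equation}
for some intervals $I_h\subseteq[-X,X]$.

The last summand has period $6^\kappa q_3$, and its Fourier coefficients are $\lle q_3^{-1/2}(h,Q)\Delta$. By completion, the inner sum is $\lle q_3^{-1/2}(h,Q)\Delta(X+q_3)$. The right side of \eqref{VdC} is therefore
\[ \lle Xq_2+\Delta X\big(Xq_3^{-1/2}+q_3^{1/2}\big)\ll\Delta X^2\sigma^2.\qedhere \]
\end{proof}

\section{Amplification}

By the approximate functional equation \cite[Theorem 5.3 and Proposition 5.4]{IK} and a dyadic partition of unity,
\begin{equation}\label{AFE}
|L(\tfrac12,\chi)|^2\lle1+\frac{|S|^2}M,\qquad S=\sum_m\chi(m)w\Big(\frac mM\Big),
\end{equation}
for some $1\leqslant M\lle q^{1/2}$ and some smooth $w$ supported in $[\frac12,2]$ with $w^{(j)}\ll_j1$.

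Let $(\log q)^2\leqslant D\leqslant q^2$, and let $\mathcal{P}$ be the set of primes in $[D,2D]$ not dividing $q$. Then $|\mathcal{P}|\gg D/\log D$. Define
\[ \Omega(\ell_1,\ell_2,h,y)=\frac D{\ell_1}\int w\Big(\frac{\ell_2u}{\ell_1}+\frac{q_1h}{\ell_1M}\Big)\overline{w(u)}\,e\Big(-\frac{Muy}{Q\ell_1}\Big)\,\mathrm{d}u. \]
For $\ell_1,\ell_2\in\mathcal{P}$, this vanishes unless $|h|\leqslant4DM/q_1$. For such $h$ and real $\ell_1,\ell_2\in[D/2,4D]$, integration by parts gives
\begin{equation}\label{Omega}
(D\partial_{\ell_1})^{i_1}(D\partial_{\ell_2})^{i_2}\Big(\frac{QD}M\partial_y\Big)^{i_3}\Omega\ll_{i_1,i_2,i_3,C}\Big(1+\frac{M|y|}{QD}\Big)^{-C}
\end{equation}
for every $C>0$.

\begin{lemma}\label{Amplify}
We have
\[ \frac{|S|^2}M\lle\frac{q_1+Q^{1/2}}D+\frac{q^{1/2}}Q+\sum_{g\mid Q}|E_g|, \]
where
\begin{multline*}
E_g=\frac{q_1g^{1/2}}{D^3Q^{1/2}}\sum_{\substack{\ell_1,\ell_2\in\mathcal{P}\\ \ell_1\neq\ell_2}}\overline{\chi(\ell_1)}\chi(\ell_2)\sum_{h,y\in g\Z\setminus\{0\}}\Omega(\ell_1,\ell_2,h,y)\\
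\times K_{q_1g}\Big(\overline{\ell_1\ell_2}\,\frac{hy}{g^2}\Big)e\Big(-\frac{q_1hy\,\overline{Q\ell_2}}{\ell_1}\Big).
\end{multline*}
\end{lemma}

\begin{proof}
Write $\chi=\chi_0\chi_1$ with $\chi_1=\chi^{[q_1]}$. The modulus of $\chi_0$ divides $q_1$, so
\[ |\mathcal{P}|\,S=\sum_{b\bmod q_1}\chi_0(b)\sum_{\ell\in\mathcal{P}}\overline{\chi(\ell)}\sum_{\ell m\equiv b\ (q_1)}\chi_1(\ell m)w\Big(\frac mM\Big). \]
We apply the Cauchy--Schwarz inequality in $b$ and put $\ell_2m_2=x$, $\ell_1m_1=x+q_1h$. This gives
\begin{equation}\label{CS}
\frac{|S|^2}M\leqslant\frac{q_1}{|\mathcal{P}|^2M}\sum_{\ell_1,\ell_2\in\mathcal{P}}\overline{\chi(\ell_1)}\chi(\ell_2)\sum_{h\in\Z}T(\ell_1,\ell_2,h),
\end{equation}
where
\[ T(\ell_1,\ell_2,h)=\sum_{\substack{\ell_2\mid x\\ \ell_1\mid x+q_1h}}\chi_1(x+q_1h)\overline{\chi_1(x)}\,w\Big(\frac{x+q_1h}{\ell_1M}\Big)\overline{w\Big(\frac x{\ell_2M}\Big)}. \]

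For $h=0$, we have $T\ll M$ if $\ell_1=\ell_2$ and $T\ll M/D$ otherwise. These terms contribute $\lle q_1/D$ to \eqref{CS}.

Let $h\neq0$ and $\ell_1=\ell_2=\ell$. Then $x=\ell m$ and $h=\ell h'$ with $|h'|\leqslant2M/q_1$. Poisson summation in $m$ modulo $Q$, with Lemmas~\ref{Descent}, \ref{Selberg} and \ref{Kernel}, gives $T\lle(h',Q)(Q^{1/2}+M/Q)$. These terms contribute $\lle(Q^{1/2}+M/Q)/D$.

Finally, let $h\neq0$ and $\ell_1\neq\ell_2$. Poisson summation modulo $Q\ell_1\ell_2$ and the Chinese remainder theorem give
\[ T(\ell_1,\ell_2,h)=\frac M{QD}\sum_{y\in\Z}\Omega(\ell_1,\ell_2,h,y)\,\mathcal{S}_{q_1}\big(h,y\,\overline{\ell_1\ell_2}\big)e\Big(-\frac{q_1hy\,\overline{Q\ell_2}}{\ell_1}\Big). \]
By Lemma~\ref{Selberg}, the terms with $y=0$ contribute $\lle M/Q\lle q^{1/2}/Q$, and the others give the sums $E_g$.
\end{proof}

Estimating $E_g$ trivially gives
\begin{equation}\label{Trivial}
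E_g\lle g^{-3/2}Q^{1/2}D.
\end{equation}
We can do better because the oscillating factors in $E_g$ depend on $h$ and $y$ only through their product. Put $X=q^\epsilon D^2Q/q_1$.

\begin{lemma}\label{Dual}
If $X<g^2$, then $E_g\ll q^{-1}$. Otherwise, suppose that \eqref{LS} holds for $K_{q_1g}$ with the parameters $X/g^2$, $N=4D^2$ and $\sigma=\sigma_g$. Then
\[ E_g\lle g^{-3/2}Q^{1/2}\big(1+D\sigma_g^{1/2}\big). \]
\end{lemma}

\begin{proof}
By \eqref{Omega}, the terms with $|hy|>X$ are negligible, which proves the first claim. In the remaining terms, we multiply $\Omega$ by a fixed smooth cutoff in $(\ell_1/D,\ell_2/D)$ equal to $1$ on $[1,2]^2$, and apply Fourier inversion:
\[ \Omega(\ell_1,\ell_2,h,y)=\int_{\mathbb{R}^2}\widehat\Omega(\xi;h,y)\,e\Big(\frac{\xi_1\ell_1+\xi_2\ell_2}D\Big)\,\mathrm{d}\xi,\qquad \widehat\Omega(\xi;h,y)\ll(1+|\xi|)^{-3}. \]
We fix $\xi$ and treat $\ell_1<\ell_2$ and $\ell_1>\ell_2$ separately, so that $m=\ell_1\ell_2$ determines the pair. Each $k=hy/g^2$ arises from $\lle1$ pairs $(h,y)$. Up to a negligible error, it follows that
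\[ E_g\lle\frac{q_1g^{1/2}}{D^3Q^{1/2}}\sum_{0<|k|\leqslant X/g^2}\bigg|\sum_{\substack{m\leqslant4D^2\\ (m,q)=1}}c_mK_{q_1g}(\bar mk)e(\alpha_mk)\bigg| \]
for some $|c_m|\leqslant1$ and $\alpha_m\in\mathbb{R}$ independent of $k$. By the Cauchy--Schwarz inequality and \eqref{LS}, the sum over $k$ is $\lle Xg^{-2}D(1+D\sigma_g^{1/2})$.
\end{proof}

\section{Application to $L$-functions}

It remains to choose the parameters.

\begin{proof}[Proof of Theorem~\ref{Factor}]
We apply Theorem~\ref{Sieve} to the factorizations of Lemma~\ref{Descent}. It shows that Lemma~\ref{Dual} holds with
\[ \sigma_g=g^{3/2}\Big(X^{-1/2}\big(q_2^{1/2}+q_3^{1/4}\big)+q_3^{-1/4}\Big). \]
Lemma~\ref{Amplify} then gives
\begin{equation}\label{Final}
\frac{|S|^2}M\lle\frac{q_1}D+\frac{q^{1/2}}Q+Q^{1/2}+D^{1/2}q^{1/4}\big(q_2^{1/4}+q_3^{1/8}\big)+DQ^{1/2}q_3^{-1/8}.
\end{equation}
Put
\[ Z=q^{1/6}q_1^{1/3}\big(q_2^{1/6}+q_3^{1/12}\big)+(qq_1)^{1/4}q_3^{-1/16}, \]
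and note that $Z\geqslant q^{1/2}/Q$. We take $D=(\log q)^2\max(1,q_1/Z)$. If $Z\leqslant q_1$, the right side of \eqref{Final} is $\lle Q^{1/2}+Z$. If $Z>q_1$, the same bound follows from Lemma~\ref{Amplify} and \eqref{Trivial}. We conclude by \eqref{AFE}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
Passing to the inducing primitive character changes $L(\frac12,\chi)$ by a factor $\lle1$, so we may assume that $\chi$ is primitive.

For $p^n\,\|\,q$, we let $f_1$ be $\lfloor5n/14\rfloor$ or $\lceil5n/14\rceil$. Switching from floor to ceiling one prime at a time, we pass from a value $q_1\leqslant q^{5/14}$ to a value $q_1\geqslant q^{5/14}$ in steps of ratio at most $P$. So we can arrange that
\[ P^{-1/2}\leqslant q_1/q^{5/14}\leqslant P^{1/2}. \]
Note that $p\mid q_1$ whenever $p^3\mid q$.

For $p^f\,\|\,Q$, we let $f_2\in\{0,f\}$ if $f\leqslant2$, and $f_2\in\{\lfloor f/3\rfloor,\lceil f/3\rceil\}$ if $f\geqslant3$. All these choices are admissible. The steps now have ratio at most $P^2$, so we can arrange that
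\[ P^{-4/3}\leqslant q_2/Q^{1/3}\leqslant P^{2/3}. \]
Theorem~\ref{Factor} gives
\[ L(\tfrac12,\chi)\lle(q/q_1)^{1/4}+P^{1/18}q^{1/9}q_1^{5/36}+P^{1/48}q^{5/48}q_1^{7/48}. \]
The first two terms are at most $P^{1/8}q^{9/56}$. The third is at most $P^{3/32}q^{5/32}$, which is smaller.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Powers}]
Theorem~\ref{Main} covers all $n\geqslant22$. Let $n\leqslant21$; we may then assume that $p$ is large. An imprimitive character has conductor at most $q^{20/21}$, and the Weyl bound \cite{PY} suffices for it. So let $\chi$ be primitive.

\medskip
\textbf{1. The cases $n=11,14,16,17,19,20,21$.} The bound of Theorem~\ref{Factor} saves a power over $q^{1/6}$ if
\[ n<3f_1,\qquad 2f_1+f_2<n,\qquad 4f_1+f_3<2n,\qquad 12f_1<4n+3f_3. \]
These inequalities hold when $(f_1,f_2,f_3)$ is, respectively,
\[ (4,2,5),\ (5,3,6),\ (6,3,7),\ (6,4,7),\ (7,4,8),\ (7,5,8),\ (8,4,9). \]

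\medskip
In the remaining cases, we take $q_2=p$ and choose $q_1$ so that $Q\mid q_1^2$. Then $q_1^{-1}\log_p(1+q_1/x)\equiv(x+q_1/2)^{-1}\pmod Q$, so $K$ is an additive character times a Kloosterman sum. Sali\'e's evaluation \cite[\S12.3]{IK} gives
\begin{equation}\label{Salie}
K(k)=\gamma\,e(\beta k)\sum_{\substack{\rho\bmod Q,\ p\nmid\rho\\ \rho^2\equiv Ak\ (Q)}}\Big(\frac\rho Q\Big)e\Big(\frac{2\rho}Q\Big),
\end{equation}
with constants $|\gamma|=1$ and $\beta\in\mathbb{R}$. We will have $D\leqslant p^{3/4}$ and $Q\geqslant q^{1/2}$. Using \eqref{Trivial} for $g\geqslant p$, we can write Lemma~\ref{Amplify} as
\begin{equation}\label{Reduced}
\frac{|S|^2}M\lle\frac{q_1}D+|E_1|.
\end{equation}

\medskip
\textbf{2. The cases $n=3j$ with $3\leqslant j\leqslant6$.} Take $q_1=p^j$. In $E_1$, we fix $\ell_1,\ell_2,h$ and write $y=y_0+pz$. We may assume that $p\nmid hy_0$. By \eqref{Omega}, the weight is smooth in $z$ on the scale $QD/(pM)\geqslant p^{1/3}$.

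The roots in \eqref{Salie} are $\rho=\pm\rho_0(1+pz/y_0)^{1/2}$. So the phase is, modulo $1$, a polynomial in $z$ of degree $d=2j-1\geqslant5$ whose leading coefficient has denominator exactly $p$. By Weyl's inequality \cite[Lemma 2.4]{Vau}, the exponential sum over any $J$ consecutive values of $z$ is
\[ \ll J^{1+\epsilon}\big(p^{-1}+J^{-1}+pJ^{-d}\big)^{2^{1-d}}. \]
By partial summation, we save $p^{-c}$ in \eqref{Trivial}, for an absolute $0<c<1$. Thus \eqref{Reduced} is $\lle p^j(D^{-1}+Dp^{-c})$, and we take $D=p^{c/2}$.

\medskip
\textbf{3. The cases $n=8,13$.} Take
\[ (q_1,D,r)=(p^3,p^{7/20},p)\ \text{ if }n=8,\qquad (q_1,D,r)=(p^5,p^{7/10},p^2)\ \text{ if }n=13. \]
Put $Y=q_1/D^2$ and $Q'=Q/r^2$, so that $r\leqslant Q'^{1/2}\leqslant Y\leqslant Q'$. We claim that, for our value of $X$, \eqref{LS} holds with
\begin{equation}\label{NewSigma}
\sigma=p^{-1}+Q^{-1/2}Y^{3/4}Q'^{1/8}.
\end{equation}

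We majorize the condition $|k|\leqslant X$ by $V(k/X)$, where $V\geqslant0$ is a Schwartz function with $\widehat V$ compactly supported, and open the square. The pairs $m\neq m'$ with $p\mid m-m'$ are bounded trivially, and they account for the term $p^{-1}$. For the other pairs, we insert \eqref{Salie} and write the second root as $\tau\rho$, where $\tau^2\equiv m\bar m'\pmod Q$. For each of the at most two values of $\tau$, Poisson summation in $k$ gives
\[ \frac XQ\sum_{y\in\Z}\widehat V\Big(X\Big(\frac yQ-\alpha\Big)\Big)\sum_{\rho\bmod Q,\ p\nmid\rho}e\Big(\frac{m\bar Ay\rho^2+2(1-\tau)\rho}Q\Big) \]
with some real $\alpha$. Since $p\nmid1-\tau$, the inner sum vanishes if $p\mid y$. Otherwise it equals $\gamma'Q^{1/2}(\frac yQ)e(u\bar y/Q)$, with $|\gamma'|=1$ and $p\nmid u$, both independent of $y$. By partial summation, \eqref{NewSigma} reduces to
\begin{equation}\label{ShortKl}
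U:=\sum_{y\in I,\ p\nmid y}\Big(\frac yQ\Big)e\Big(\frac{u\bar y}Q\Big)\lle Y^{3/4}Q'^{1/8}
\end{equation}
for intervals $I$ of length $O(Y)$.

We difference twice as in \eqref{VdC}, with shifts $rh_1$ and $rh_2$. The phase becomes $uh_1h_2\theta(y)/Q'$, where
\[ \theta(y)=\frac{2y+rh_1+rh_2}{y(y+rh_1)(y+rh_2)(y+rh_1+rh_2)}\equiv\frac2{y^3}\pmod p. \]
The resulting function of $y$ has Fourier coefficients $\ll Q'^{-1/2}(h_1h_2,Q')$. Indeed, this is trivial if $Q'\mid ph_1h_2$. Otherwise it follows from Lemma~\ref{Stationary}, with at most four classes modulo $p$ contributing. Completion now gives
\[ |U|^2\lle rY+Y\big(rY+YQ'^{1/2}\big)^{1/2}\ll Y^{3/2}Q'^{1/4}, \]
which is \eqref{ShortKl}.

Thus $\sigma\ll p^{-2/5}$ for $n=8$ and $\sigma\ll p^{-4/5}$ for $n=13$. By Lemma~\ref{Dual} and \eqref{Reduced}, $|L(\frac12,\chi)|^2$ is $\lle p^{53/20}$ and $\lle p^{43/10}$, respectively. Since $\frac{53}{20}<\frac83$ and $\frac{43}{10}<\frac{13}3$, the proof is complete.
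\end{proof}

\begin{thebibliography}{99}

\bibitem{BI} E. Bombieri and H. Iwaniec, \emph{On the order of $\zeta(\frac12+it)$}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{13} (1986), 449--472.

\bibitem{Bou} J. Bourgain, \emph{Decoupling, exponential sums and the Riemann zeta function}, J. Amer. Math. Soc. \textbf{30} (2017), 205--224.

\bibitem{Bur} D. A. Burgess, \emph{On character sums and $L$-series. II}, Proc. London Math. Soc. (3) \textbf{13} (1963), 524--536.

\bibitem{dFP} A. de Faveri and M. Pandey, \emph{The sixth moment of the Riemann zeta function}, arXiv:2610.01035.

\bibitem{FKMS} \'E. Fouvry, E. Kowalski, Ph. Michel, and W. Sawin, \emph{Lectures on applied $\ell$-adic cohomology}, Contemp. Math. \textbf{740} (2019); arXiv:1712.03173.

\bibitem{FI} J. Friedlander and H. Iwaniec, \emph{A mean-value theorem for character sums}, Michigan Math. J. \textbf{39} (1992), 153--159.

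\bibitem{HB1} D. R. Heath-Brown, \emph{Hybrid bounds for Dirichlet $L$-functions}, Invent. Math. \textbf{47} (1978), 149--170.

\bibitem{HB2} D. R. Heath-Brown, \emph{The twelfth power moment of the Riemann zeta-function}, Quart. J. Math. \textbf{29} (1978), 443--462.

\bibitem{Irv} A. J. Irving, \emph{Estimates for character sums and Dirichlet $L$-functions to smooth moduli}, Int. Math. Res. Not. (2016); arXiv:1503.07156.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.

\bibitem{Jut} M. Jutila, \emph{Lectures on a method in the theory of exponential sums}, Tata Institute of Fundamental Research, 1987.

\bibitem{Ka1} N. M. Katz, \emph{Gauss sums, Kloosterman sums, and monodromy groups}, Ann. of Math. Stud. 116, 1988.

\bibitem{Ka2} N. M. Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Stud. 124, 1990.

\bibitem{LV} \emph{Large values of the derivatives of Dirichlet $L$-functions at their zeros}, arXiv:2612.27845.

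\bibitem{MZ} X. Miao and H. Zhang, \emph{Sixth and twelfth moments of Dirichlet $L$-functions in prime power moduli}, arXiv:2611.24820.

\bibitem{Mil} D. Mili\'cevi\'c, \emph{Sub-Weyl subconvexity for Dirichlet $L$-functions to prime power moduli}, Compos. Math. \textbf{152} (2016), 825--875.

\bibitem{MW} D. Mili\'cevi\'c and D. White, \emph{Twelfth moment of Dirichlet $L$-functions to prime power moduli}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{22} (2021), 1879--1898.

\bibitem{Nun} R. M. Nunes, \emph{The twelfth moment of Dirichlet $L$-functions with smooth moduli}, Int. Math. Res. Not. (2021); arXiv:1802.05180.

\bibitem{OAI} OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$}, preprint, 2026.

\bibitem{PY} I. Petrow and M. P. Young, \emph{The fourth moment of Dirichlet $L$-functions along a coset and the Weyl bound}, Duke Math. J. \textbf{172} (2023), 1879--1960.

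\bibitem{Vau} R. C. Vaughan, \emph{The Hardy--Littlewood method}, 2nd ed., Cambridge Univ. Press, 1997.

\bibitem{WX} J. Wu and P. Xi, \emph{Arithmetic exponent pairs for algebraic trace functions and applications}, with an appendix by W. Sawin, Algebra Number Theory \textbf{15} (2021); arXiv:1603.07060.

\bibitem{You} M. P. Young, \emph{Remarks on the distribution of Dirichlet $L$-functions along cosets}, arXiv:2605.07869.

\end{thebibliography}

\end{document}
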